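\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newenvironment{proof}{\addvspace{\medskipamount}\par\noindent{\it Proof}.}
{\unskip\nobreak\hfill$\Box$\par\addvspace{\medskipamount}}

\newcommand{\M}{\mathbb M}
\newcommand{\Ho}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\Rt}{\mathfrak R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Lichnerowicz, Obata and Bonnet-Myers theorems on contact manifolds without transverse symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the sharp Lichnerowicz estimate for the sub-Laplacian, the Obata sphere theorem and a Bonnet-Myers theorem on contact metric manifolds of every dimension, under a single Ricci type lower bound. No symmetry, integrability or control on derivatives of the torsion is required. On CR manifolds the hypothesis is exactly that of Greenleaf. In particular, the CR Lichnerowicz-Obata theorem holds in dimension three with no assumption on the Paneitz operator. We also show that the corresponding statement for seven-dimensional quaternionic contact manifolds is false.
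\end{abstract}

\tableofcontents

\section{Introduction}

On a complete Riemannian manifold, a positive lower bound on the Ricci curvature gives compactness, a sharp bound on the first eigenvalue, and rigidity in the case of equality. For sub-Riemannian manifolds with transverse symmetries, the first of these results is due to Baudoin-Garofalo \cite{BG} and the other two to Baudoin-Kim \cite{BK}, who asked what can be proved when the symmetries are absent.

Without symmetries a torsion tensor appears, and the best understood case is that of a compact strictly pseudoconvex CR manifold of dimension $2n+1$. For $n\ge2$, the sharp eigenvalue estimate was obtained by Greenleaf \cite{Gr} and Li-Luk \cite{LL}. The case of equality was settled by Li-Wang \cite{LW}, after work of Chang-Chiu \cite{CC} and Ivanov-Vassilev \cite{IV1}. Greenleaf's argument degenerates when $n=1$, and whether these results hold in dimension three is left open in \cite{LW}. They are known if one adds the hypothesis that the CR Paneitz operator is nonnegative \cite{Chiu,IV2,LW}. This hypothesis holds on embeddable manifolds \cite{Ta}, but it fails on Rossi spheres arbitrarily close to the standard one \cite{CCY}. For non-integrable structures with $n\ge 2$, Wu-Wang \cite{WW} proved an eigenvalue estimate under a curvature condition different from the one used below.

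\

This paper treats all $H$-type manifolds of corank one, that is, all contact metric manifolds. Let $d=2n$ be the rank of the horizontal bundle, $J$ its almost complex structure, $\Ric$ the horizontal Ricci curvature, and $\tau$ half the Lie derivative of the metric along the Reeb field. Thus $\tau=0$ exactly when the Reeb field is a transverse symmetry. For a horizontal vector $X$ we set
\begin{equation}\label{R}
\Rt(X)=\Ric(X,X)-\la \tau X,JX\ra-\sqrt{3(d-1)}\,\la\tau X,X\ra .
\end{equation}

\begin{theorem}\label{main}
Let $\M$ be a connected contact metric manifold of dimension $d+1\ge3$ whose Riemannian metric is complete. Assume that $\Rt(X)\ge\rho\|X\|^2$ for all horizontal $X$, with $\rho>0$. Then:
\begin{itemize}
\item[(i)] $\M$ is compact, $\pi_1(\M)$ is finite, and the Carnot-Carath\'eodory diameter of $\M$ is at most $160\sqrt{d/\rho}$.
\item[(ii)] The first nonzero eigenvalue of the sub-Laplacian $-L$ satisfies
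\[
\lambda_1\ge\frac{\rho d}{d+2}.
\]
\item[(iii)] Equality holds in (ii) if and only if $\M$ is isometric to the Sasakian sphere $\mathbb S^{d+1}(r)$ with $r^2=(d+2)/\rho$.
\end{itemize}
\end{theorem}

On a CR manifold, the hypothesis is equivalent to Greenleaf's, with the same constant (Proposition \ref{green}). So (ii) and (iii) settle the three-dimensional problem. They also cover non-integrable structures, and they reprove the known CR results for $n\ge2$.

To our knowledge, (i) is new for CR manifolds with torsion in every dimension. The earlier compactness criteria involve derivatives of the torsion or, for $n\ge2$, a lower bound on the Ricci curvature from which the holomorphic sectional curvature has been subtracted. See Rumin \cite{Ru}, Baudoin-Wang \cite{BW} and Agrachev-Barilari-Rizzi \cite{ABR}, and also Baudoin-Yang \cite{BY} for foliations. The constant in (i) is not sharp, but the order $\sqrt{d/\rho}$ is that of the sphere.

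\

The main idea is to write a Bochner formula for the non-symmetric operator
\[
A=\dv\big((1+cJ)\nabla\,\cdot\,\big),\qquad c=\sqrt{\frac3{d-1}},
\]
where $\nabla$ is the horizontal gradient. It differs from $L$ by a multiple of the Reeb field, so the two operators have the same quadratic form. For this value of $c$, the vertical term that obstructs the usual argument becomes part of the square $(Au)^2$.

Quaternionic contact geometry has an exceptional dimension too. Ivanov-Petkov-Vassilev proved the Lichnerowicz-Obata theorem in dimension at least eleven \cite{IPV1,IPV3}. In dimension seven it is known under an additional Paneitz type hypothesis \cite{IPV2,MV}. Here the answer is the opposite of the CR one.

\begin{theorem}\label{qc}
Without the Paneitz type hypothesis, the eigenvalue estimate of \cite{IPV2} fails for some quaternionic contact structures on $\mathbb S^7$ that are conformal and arbitrarily close to the standard one.
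\end{theorem}

Section 2 fixes the notation and establishes the Bochner formula for $A$. Parts (ii), (iii) and (i) of Theorem \ref{main} are proved in Sections 3, 4 and 5 respectively. Section 6 contains the proof of Theorem \ref{qc}.

\section{The twisted Bochner formula on contact metric manifolds}

Let $\M$ be a smooth connected manifold of dimension $d+1=2n+1$, with a contact form $\theta$, Reeb field $Z$ and horizontal bundle $\Ho=\ker\theta$. Let $g=\la\cdot,\cdot\ra$ be a metric on $\Ho$, and define $J:\Ho\to\Ho$ by $\la JX,Y\ra=\dd\theta(X,Y)$. The letters $X,Y$ always denote horizontal vectors, and $e_1,\dots,e_d$ is a local orthonormal frame of $\Ho$.

\begin{definition}
We call $\M$ a contact metric manifold if $J^2=-\mathbf{Id}_\Ho$.
\end{definition}

We assume this until the end of Section 5. We extend $g$ by $g(Z,\cdot)=0$ and consider the Riemannian metrics $g_\varepsilon=g+\varepsilon^{-1}\theta\otimes\theta$, $\varepsilon>0$. Completeness refers to any one of them. Integrals are taken with respect to $\mu=\theta\wedge(\dd\theta)^n$, which is preserved by $Z$.

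The symmetric endomorphism $\tau$ of $\Ho$ is defined by $(\mathcal L_Zg)(X,Y)=2\la\tau X,Y\ra$. From $\mathcal L_Z\dd\theta=0$ we get $\mathcal L_ZJ=-2\tau J$. Since $\mathcal L_ZJ$ anticommutes with $J$, we have $\tau J=-J\tau$.

We use the connection for which $\nabla Z=0$, $\nabla_ZX=[Z,X]+\tau X$, and $\nabla_XY$ is the horizontal part of the Levi-Civita derivative for $g_\varepsilon$. It is metric and independent of $\varepsilon$. It satisfies $\nabla_ZJ=0$, and its torsion is
\[
T(X,Y)=\la JX,Y\ra Z,\qquad T(Z,X)=\tau X .
\]
We denote its curvature by $\mathbf R$ and set $\Ric(X,Y)=\sum_i\la\mathbf R(e_i,X)Y,e_i\ra$. The manifold is CR when $\nabla J=0$, which is automatic if $d=2$. In that case $\nabla$ is the Tanaka-Webster connection.

The Yang-Mills condition
\begin{equation}\label{YM}
\sum_i(\nabla_{e_i}J)e_i=0
\end{equation}
always holds. Indeed, since $\dd\theta$ is closed, the cyclic sum of $\la(\nabla_{X_1}J)X_2,X_3\ra$ vanishes on $\Ho$. Taking $(X_1,X_2)=(e_i,Je_i)$ and summing gives $2\sum_i(\nabla_{e_i}J)Je_i=0$, and $\nabla_{e_i}J$ anticommutes with $J$.

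\

For a function $u$, we write $\nabla u$ for the \emph{horizontal} gradient. The divergence with respect to $\mu$ of a horizontal field $W$ is $\dv W=\sum_i\la\nabla_{e_i}W,e_i\ra$, and the sub-Laplacian is $Lu=\dv\nabla u$. Let $S_u$ be the trace-free symmetric part of the horizontal Hessian, and $\|S_u\|$ its Hilbert-Schmidt norm. The expression of $T$ gives
\begin{equation}\label{hess}
\nabla_X\nabla u=S_uX+\frac{Lu}{d}X-\frac{Zu}2JX,\qquad \nabla_Z\nabla u=\nabla Zu-\tau\nabla u .
\end{equation}
From \eqref{YM} and \eqref{hess} we obtain
\begin{align}
\dv(J\nabla u)&=nZu,\label{divJ}\\
\nabla\|\nabla u\|^2&=2S_u\nabla u+\frac{Lu}n\nabla u+(Zu)J\nabla u,\label{gradH}\\
Z\|\nabla u\|^2&=2\la\nabla u,\nabla Zu\ra-2\la\tau\nabla u,\nabla u\ra.\label{gradV}
\end{align}

The following constants are used throughout:
\[
\alpha=\frac{d-1}d,\qquad c=\sqrt{\frac3{d-1}},\qquad \gamma=2n\alpha c=\sqrt{3(d-1)},\qquad K=1+c^2=\frac{d+2}{d-1}.
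\]
Note that $\la(1+cJ)X,X\ra=\|X\|^2$ and $\|(1+cJ)X\|^2=K\|X\|^2$. By \eqref{divJ},
\[
Au=\dv\big((1+cJ)\nabla u\big)=Lu+cnZu .
\]

\begin{theorem}[Twisted Bochner formula]\label{bochner}
For every $u\in C^\infty(\M)$,
\begin{multline}\label{B}
\|S_u\|^2+\Rt(\nabla u)+\alpha\la(1+cJ)\nabla u,\nabla Au\ra\\
=\dv\big((1-\gamma J)S_u\nabla u\big)+\frac{\gamma(n+1)}2Z\|\nabla u\|^2 .
\end{multline}
In particular, if $\M$ is compact,
\begin{equation}\label{IB}
\alpha\int_\M(Au)^2=\int_\M\|S_u\|^2+\int_\M\Rt(\nabla u).
\end{equation}
\end{theorem}

\begin{proof}
Apply the Ricci identity $\nabla^2_{e_i,X}-\nabla^2_{X,e_i}=\mathbf R(e_i,X)-\nabla_{T(e_i,X)}$ to $\nabla u$, take the inner product with $e_i$ and sum. By \eqref{YM} and \eqref{hess}, this gives
\[
\sum_i\la(\nabla_{e_i}S_u)X,e_i\ra-\alpha XLu-\frac12\la JX,\nabla Zu\ra=\Ric(X,\nabla u)+\la\nabla Zu-\tau\nabla u,JX\ra .
\]
With $X=\nabla u$ we get
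\begin{multline}\label{B1}
\alpha\la\nabla u,\nabla Lu\ra+\frac32\la J\nabla u,\nabla Zu\ra\\
=\dv(S_u\nabla u)-\|S_u\|^2-\Ric(\nabla u,\nabla u)+\la\tau\nabla u,J\nabla u\ra .
\end{multline}
Next, apply $\dv\circ J$ to \eqref{gradH} and use \eqref{divJ}. The two terms in $Lu\,Zu$ cancel, leaving
\[
nZ\|\nabla u\|^2=2\dv(JS_u\nabla u)+\frac1n\la J\nabla u,\nabla Lu\ra-\la\nabla u,\nabla Zu\ra .
\]
Together with \eqref{gradV}, this yields
\begin{multline}\label{B2}
\la J\nabla u,\nabla Lu\ra+n\la\nabla u,\nabla Zu\ra\\
=2n\left(\frac{n+1}2Z\|\nabla u\|^2+\la\tau\nabla u,\nabla u\ra-\dv(JS_u\nabla u)\right).
\end{multline}
Add $\alpha c$ times \eqref{B2} to \eqref{B1}. Since $\alpha c^2n=3/2$, the left side of the sum is $\alpha\la(1+cJ)\nabla u,\nabla Au\ra$. This proves \eqref{B}, and \eqref{IB} follows by integration by parts.
\end{proof}

We now compare $\Rt$ with the tensor used in CR geometry. The Webster Ricci curvature of a CR manifold is the Hermitian form
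\[
\Ric_W(X)=-\frac12\sum_i\la\mathbf R(e_i,Je_i)X,JX\ra .
\]
In real notation, Greenleaf's condition (in its corrected form \cite[(1.3)]{LW}) reads
\begin{equation}\label{G}
\Ric_W(X)+(n+1)\la\tau X,JX\ra\ge\rho\|X\|^2\qquad\text{for all }X\in\Ho .
\end{equation}

\begin{proposition}\label{green}
On a CR manifold, \eqref{G} holds if and only if $\Rt(X)\ge\rho\|X\|^2$ for all $X\in\Ho$.
\end{proposition}

\begin{proof}
By the first Bianchi identity, $\mathbf R(X_1,X_2)X_3$ and $\la JX_1,X_2\ra\tau X_3$ have the same cyclic sum. Apply this to $(e_i,Je_i,X)$, take the inner product with $JX$ and sum. Since $\mathbf R$ commutes with $J$, the result is
\[
-2\Ric_W(X)+2\Ric(X,X)=(d-2)\la\tau X,JX\ra .
\]
Therefore
\[
\Rt(X)=\Ric_W(X)+(n-2)\la\tau X,JX\ra-\gamma\la\tau X,X\ra .
\]
Replacing $X$ by $e^{tJ}X$ leaves $\Ric_W(X)$ unchanged and rotates the pair $(\la\tau X,X\ra,\la\tau X,JX\ra)$ by the angle $-2t$. Since $(n-2)^2+\gamma^2=(n+1)^2$, there is a value of $t$ for which $\Rt(e^{tJ}X)$ is the left side of \eqref{G}.
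\end{proof}

\section{Lichnerowicz estimate}

In this section and the next, $\M$ is compact and $\Rt(X)\ge\rho\|X\|^2$ with $\rho>0$.

\begin{theorem}\label{lichne}
We have $\lambda_1\ge\dfrac{\rho d}{d+2}$.
\end{theorem}

Let us first recall where the classical argument stops. Integrating \eqref{B1} for an eigenfunction $f$ produces the term $\int_\M(Zf)^2$, which has to be bounded by $\int_\M(Lf)^2$. With transverse symmetries this is possible because $Z$ commutes with $L$. On a CR manifold, the required bound is the nonnegativity of the Paneitz operator. We avoid this term by applying the Bochner formula to the solution of an auxiliary equation, in the spirit of the duality method of H\"ormander \cite{Ho}.

\begin{lemma}\label{key}
Let $Lf=-\lambda f$. There is a unique smooth function $u$ of mean zero such that $Au=Lf$, and
\begin{multline}\label{deficit}
\left(\alpha\lambda-\frac\rho K\right)\int_\M\|\nabla f\|^2=\int_\M\|S_u\|^2+\int_\M\big(\Rt(\nabla u)-\rho\|\nabla u\|^2\big)\\
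+\frac\rho K\int_\M\|(1+cJ)\nabla u-\nabla f\|^2 .
\end{multline}
\end{lemma}

\begin{proof}
The operator $L$ has discrete spectrum and its kernel consists of the constants. Hence the bilinear form $\int_\M\la(1+cJ)\nabla u,\nabla v\ra$ is bounded and coercive on the functions of mean zero in the horizontal Sobolev space. The Lax-Milgram theorem gives a unique $u$, which is smooth by H\"ormander's hypoellipticity theorem.

Testing the equation against $f$ gives $\int_\M\la(1+cJ)\nabla u,\nabla f\ra=\int_\M\|\nabla f\|^2$, so that
\[
\int_\M\|(1+cJ)\nabla u-\nabla f\|^2=K\int_\M\|\nabla u\|^2-\int_\M\|\nabla f\|^2 .
\]
We also have $\int_\M(Au)^2=\lambda\int_\M\|\nabla f\|^2$. Substituting these two equalities in \eqref{IB} gives \eqref{deficit}.
\end{proof}

Theorem \ref{lichne} follows: the right side of \eqref{deficit} is nonnegative, and $\alpha K=(d+2)/d$.

\section{The Obata sphere theorem}

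The Sasakian sphere $\mathbb S^{d+1}(r)$ is the round sphere of radius $r$ in $\mathbb C^{n+1}$, with $\Ho$ orthogonal to the fibers of the Hopf fibration. It has $\tau=0$, $\Ric=(d+2)r^{-2}g$ and $\lambda_1=d/r^2$, so it gives equality in Theorem \ref{lichne}. We prove the converse.

\begin{theorem}\label{obata}
If $\lambda_1=\frac{\rho d}{d+2}$, there is a diffeomorphism from $\M$ to $\mathbb S^{d+1}(r)$, $r^2=(d+2)/\rho$, which is an isometry of the horizontal bundles and maps $Z$ to a constant multiple of the Hopf field.
\end{theorem}

As in \cite{LW}, the main point is to show that the torsion vanishes. Our argument for this is different, and does not use integrability. For the rest of the section we assume $\lambda_1=\frac{\rho d}{d+2}$ and write $\kappa=\lambda_1/n$.

\begin{lemma}\label{pair}
There are nonconstant smooth functions $u,v$ such that
\begin{gather}
\nabla v=J\nabla u,\qquad Zu=-\kappa v,\qquad Zv=\kappa u,\qquad\tau\nabla u=0,\label{p1}\\
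\nabla_X\nabla u=-\frac\kappa2(uX-vJX),\qquad\nabla_X\nabla v=-\frac\kappa2(vX+uJX),\label{p2}
\end{gather}
and such that $\|\nabla u\|^2+\frac\kappa2(u^2+v^2)$ is constant.
\end{lemma}

\begin{proof}
Let $f$ be an eigenfunction for $\lambda_1$, and let $u$ be given by Lemma \ref{key}. By \eqref{deficit},
\[
S_u=0,\qquad\nabla f=(1+cJ)\nabla u .
\]
Set $v=(f-u)/c$ and $f^*=v-cu$. These functions have mean zero, and $\nabla v=J\nabla u$, $\nabla f^*=J\nabla f$. From \eqref{divJ} we get
\[
Zf^*=\kappa f,\qquad Zf=Zu-\frac cnLu .
\]
Put $h=Zf+\kappa f^*$. Applying $\nabla_Z$ to $\nabla f^*=J\nabla f$ and using \eqref{hess}, we find
\begin{equation}\label{h}
\nabla h=2\tau\nabla f .
\end{equation}

\emph{Step 1: $\dd h\wedge\dd f^*=0$.} We have $\|\nabla f\|^2=K\|\nabla u\|^2$, $K\nabla u=(1-cJ)\nabla f$ and $Au=-n\kappa f$. So \eqref{gradH} gives
\[
\nabla\|\nabla f\|^2=\left(\frac{Lu}n+(Zu)J\right)(1-cJ)\nabla f=-\kappa f\nabla f+(Zf)\nabla f^* .
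\]
The function $N=\|\nabla f\|^2+\frac\kappa2(f^2+f^{*2})$ therefore satisfies $\nabla N=h\nabla f^*$. We compute $ZN$ in two ways. By \eqref{gradV} and \eqref{h}, $Z\|\nabla f\|^2=\la\nabla h,\nabla f\ra$, so
\[
ZN=\kappa fh+\la\nabla h,\nabla f\ra .
\]
By \eqref{divJ},
\[
ZN=-\frac1n\dv(h\nabla f)=\kappa fh-\frac1n\la\nabla h,\nabla f\ra .
\]
Hence $\la\nabla h,\nabla f\ra=0$ and $ZN=hZf^*$. Thus $\dd N=h\,\dd f^*$ on the whole tangent bundle, and $\dd h\wedge\dd f^*=0$.

\emph{Step 2: $h=0$.} On the open set $\Omega=\{\dd f^*\ne0\}$ we can write $\dd h=\psi\,\dd f^*$ with $\psi$ smooth. Then $\dd\psi\wedge\dd f^*=0$, and \eqref{h} becomes
\begin{equation}\label{psi}
(2\tau-\psi J)\nabla f=0\qquad\text{on }\Omega .
\end{equation}
Let $\Sigma$ be a connected component of a regular level set of $f^*$. It is compact, and $\psi$ is constant on it. Let $p$ be a maximum point of $f$ on $\Sigma$. At $p$, $\dd f$ is a multiple of $\dd f^*$, so $\nabla f$ is a multiple of $J\nabla f$. Hence $\nabla f(p)=\nabla u(p)=0$.

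Since $\dd f^*(p)\neq0$, we have $\kappa f(p)=Zf^*(p)\ne0$. So $Au(p)\ne0$, and $Lu(p)$ and $Zu(p)$ are not both zero. It follows that the map
\[
X\mapsto\nabla_X\nabla f=(1+cJ)\left(\frac{Lu}d-\frac{Zu}2J\right)X
\]
is invertible at $p$. Differentiating \eqref{psi} at $p$ now gives $2\tau=\psi J$ at that point. One side is symmetric and the other is skew-symmetric, so $\psi(p)=0$.

Thus $\psi$ vanishes on all regular level sets of $f^*$. Their union is dense in $\Omega$ by Sard's theorem, so $\nabla h=0$ on $\Omega$. Outside $\Omega$ we have $\nabla f=0$, and $\nabla h=0$ by \eqref{h}. So $h$ is constant, and it has mean zero.

\emph{Step 3.} We now know that $N$ is constant, $\tau\nabla f=0$ and $Zf=-\kappa f^*$. Since $Ku=f-cf^*$ and $Kv=cf+f^*$, this gives \eqref{p1} and the last assertion of the lemma. Moreover $Lf^*=nZf=-\lambda_1f^*$, and $\nabla f^*=(1+cJ)\nabla v$ gives $Av=Lf^*$. We may therefore apply \eqref{deficit} to $f^*$, and we obtain $S_v=0$. As $u$ and $v$ are both eigenfunctions for $\lambda_1$, \eqref{p2} follows from \eqref{hess}.
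\end{proof}

We can now prove Theorem \ref{obata}.

\begin{proof}
Let $W=\nabla u$, and regard $\tau$ also as the bilinear form $\frac12\mathcal L_Zg$. If $B$ is a symmetric tensor with $B(Z,\cdot)=0$, then
\begin{equation}\label{lie}
(\mathcal L_WB)(X,Y)=(\nabla_WB)(X,Y)+B(\nabla_XW,Y)+B(X,\nabla_YW),
\end{equation}
and likewise with $\nabla v$ in place of $W$. By \eqref{p2}, we have $\mathcal L_Wg=-\kappa ug$ and $\mathcal L_{\nabla v}g=-\kappa vg$ on $\Ho$. By \eqref{hess} and \eqref{p1},
\[
[Z,W]=\nabla Zu-2\tau W=-\kappa\nabla v .
\]
Since the flow of $Z$ preserves $\Ho$, we obtain on $\Ho$
\[
2\mathcal L_W\tau=\mathcal L_Z\mathcal L_Wg-\mathcal L_{[Z,W]}g=\kappa^2vg-2\kappa u\tau-\kappa^2vg=-2\kappa u\tau .
\]
By \eqref{lie} and \eqref{p2}, this says that $\nabla_W\tau=-\kappa v\,\tau J$. As $\tau J$ is orthogonal to $\tau$, the function $\|\tau\|^2$ is constant along the flow of $W$.

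Along an integral curve of $W$, the bounded function $u$ has derivative $\|W\|^2$. So the curve accumulates at a zero $p$ of $W$. By the last assertion of Lemma \ref{pair}, $u$ and $v$ do not both vanish at $p$, so $X\mapsto\nabla_XW$ is invertible there. Differentiating $\tau W=0$ at $p$ gives $\tau(p)=0$. We conclude that $\tau=0$ on $\M$.

The end of the proof is the standard one, see \cite{BK,LW}. Take $\varepsilon=1/(2\kappa)$. Since $\tau=0$, the Levi-Civita connection $D$ of $g_\varepsilon$ satisfies
\[
D_XY=\nabla_XY-\frac12\la JX,Y\ra Z,\qquad D_XZ=\kappa JX,\qquad D_ZZ=0 .
\]
By \eqref{p1} and \eqref{p2},
\[
D^2u(X,Y)=-\frac\kappa2u\la X,Y\ra,\qquad D^2u(X,Z)=0,\qquad D^2u(Z,Z)=-\kappa^2u .
\]
That is, $D^2u=-\frac\kappa2u\,g_\varepsilon$. By Obata's theorem \cite{Ob}, $(\M,g_\varepsilon)$ is the round sphere of radius $r$, with $r^2=2/\kappa=(d+2)/\rho$. The field $Z$ is Killing, so $Z(x)=Mx$ for a skew-symmetric matrix $M$. It has constant length, so $M$ is a multiple of an orthogonal complex structure. Finally, $\Ho$ is the orthogonal complement of $Z$.
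\end{proof}

\section{The Bonnet-Myers theorem}

We now assume only that $\M$ is complete and that $\Rt(X)\ge\rho\|X\|^2$ with $\rho>0$.

\begin{theorem}\label{myers}
The manifold $\M$ is compact, and its Carnot-Carath\'eodory diameter is at most
\[
20\,\frac{(d+2)^2}{d(d-1)}\sqrt{\frac d\rho}.
\]
\end{theorem}

Applying this to $\M$ and to its universal cover gives Theorem \ref{main} (i). The analytic proofs of the Myers theorem by Bakry-Ledoux \cite{BL} and Baudoin-Garofalo \cite{BG} use a curvature-dimension inequality, which we do not have. We use ground states of $A+t\varphi$ instead, where $\varphi$ is a Lipschitz potential. They allow us to lower the energy of a probability density with a controlled loss in the mean of $\varphi$.

By completeness there is a smooth proper function $r\ge0$ with $\|\nabla r\|^2+(Zr)^2\le1$. Hence there are cutoff functions $\eta_k\in C_c^\infty(\M)$ with $0\le\eta_k\uparrow1$ and $\delta_k=\sup(\|\nabla\eta_k\|+|Z\eta_k|)\to0$.

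Fix a smooth function $\varphi$ with $\|\nabla\varphi\|\le1$ and such that all the sets $\{\varphi\ge a\}$ are compact. Write $E(f)=\int_\M\|\nabla f\|^2$, and let $\W$ be the completion of $C_c^\infty(\M)$ for the squared norm $E(f)+\int_\M(1+|\varphi|)f^2$. The inclusion $\W\subset L^2$ is compact, by the local subelliptic estimate and the properness of $\varphi$.

\begin{lemma}\label{ground}
For every $t>0$ there are $\Lambda\in\mathbb R$ and a smooth positive $w\in\W$ such that $\int_\M w^2=1$ and $Aw+t\varphi w=\Lambda w$. For every $f\in\W$ with $\int_\M f^2=1$,
\begin{equation}\label{compare}
\int_\M\varphi f^2\le\int_\M\varphi w^2+\frac KtE(f).
\end{equation}
\end{lemma}

\begin{proof}
Choose $m$ such that $m-t\varphi\ge1$. The bilinear form of $-A+m-t\varphi$ is bounded and coercive on $\W$, so this operator has an inverse $G:L^2\to\W$, which is compact on $L^2$. Testing against the negative part of $Gf$ shows that $Gf\ge0$ when $f\ge0$.

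Let $f\in C_c^\infty(\M)$ be nonnegative and nonzero. Then $Gf$ is smooth, and it is positive by Bony's strong maximum principle \cite{Bo}. So $Gf\ge\delta f$ for some $\delta>0$, and the spectral radius of $G$ is positive. By the Krein-Rutman theorem it is an eigenvalue, with a nonnegative eigenfunction $w$. Hypoellipticity and Bony's principle show that $w$ is smooth and positive.

Testing the equation against $w$ gives $\Lambda=t\int_\M\varphi w^2-E(w)$. For $f\in C_c^\infty(\M)$ with $\int_\M f^2=1$, testing against $f^2/w$ gives
\[
\Lambda=t\int_\M\varphi f^2+\int_\M\left(\frac{f^2}{w^2}\|\nabla w\|^2-\frac{2f}w\la(1+cJ)\nabla w,\nabla f\ra\right)\ge t\int_\M\varphi f^2-KE(f).
\]
Inequality \eqref{compare} follows by density.
\end{proof}

The curvature enters through the next lemma. Its proof combines \eqref{B} with a divergence identity of the type used by Gidas-Spruck \cite{GS}.

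\begin{lemma}\label{energy}
The function $w$ satisfies
\[
\rho E(w)^{1/2}+\frac{E(w)^{3/2}}{dK}\le\alpha\sqrt K\,t .
\]
\end{lemma}

\begin{proof}
Put $W=(1+cJ)\nabla w$ and $q=\|\nabla w\|^2/w$. The equation for $w$ gives
\[
\la W,\nabla Aw\ra=qAw-tw\la W,\nabla\varphi\ra,
\]
and \eqref{gradH} gives
\[
\dv(qW)=\frac{n+1}nqAw+\frac2w\la S_w\nabla w,W\ra-q^2 .
\]
We eliminate $qAw$ and substitute in \eqref{B}. Since $\alpha n/(n+1)=1/K$, we get
\begin{multline}\label{NB}
\|S_w\|^2-\frac2{Kw}\la S_w\nabla w,W\ra+\frac{q^2}K+\Rt(\nabla w)\\
=\alpha tw\la W,\nabla\varphi\ra+\dv U+\frac{\gamma(n+1)}2Z\|\nabla w\|^2,
\end{multline}
where $U=(1-\gamma J)S_w\nabla w-qW/K$.

As $S_w$ is symmetric and trace-free, its operator norm is at most $\sqrt\alpha\,\|S_w\|$. The sum of the first three terms of \eqref{NB} is therefore at least
\[
Q=\left(\|S_w\|-\sqrt{\alpha/K}\,q\right)^2+\frac{q^2}{dK}.
\]
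Moreover $\|U\|\le C\sqrt Q\,\|\nabla w\|$, where $C$ denotes a constant depending only on $d$. Multiplying \eqref{NB} by $\eta_k^2$ and integrating by parts, we obtain
\[
\int_\M\eta_k^2\big(Q+\rho\|\nabla w\|^2\big)\le\alpha\sqrt K\,t\,E(w)^{1/2}+C\delta_k\left(\int_\M\eta_k^2Q+E(w)\right).
\]
We absorb the term in $Q$ on the right and let $k\to\infty$. This gives
\[
\frac1{dK}\int_\M q^2+\rho E(w)\le\alpha\sqrt K\,t\,E(w)^{1/2}.
\]
Finally, $E(w)^2=\left(\int_\M qw\right)^2\le\int_\M q^2$.
\end{proof}

We can now prove Theorem \ref{myers}.

\begin{proof}
For $j\in\mathbb Z$ let $y_j=2^j\sqrt{\rho dK}$. Let $f\in\W$ satisfy $\int_\M f^2=1$, and choose $j$ such that $E(f)\le y_{j+1}^2$. Define $t$ by
\[
\alpha\sqrt K\,t=\rho y_j+\frac{y_j^3}{dK}.
\]
By Lemmas \ref{ground} and \ref{energy}, the corresponding function $w$ satisfies
\[
E(w)\le y_j^2,\qquad\int_\M\varphi f^2\le\int_\M\varphi w^2+4\alpha K^2\sqrt{\frac d\rho}\;\frac{2^j}{1+4^j}.
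\]
We repeat this step with $(w,j-1)$ in place of $(f,j)$, and so on. Since $\sum_{j\in\mathbb Z}2^j/(1+4^j)\le5/2$, we obtain functions $w_k\in\W$ such that
\[
\int_\M w_k^2=1,\qquad E(w_k)\to0,\qquad\int_\M\varphi w_k^2\ge\int_\M\varphi f^2-R,
\]
where $R=10\alpha K^2\sqrt{d/\rho}$.

As $\varphi$ is bounded above, the sequence $(w_k)$ is bounded in $\W$. A subsequence converges in $L^2$ and almost everywhere to a function of norm one with zero horizontal gradient, that is, to a nonzero constant. Hence $\mu(\M)<\infty$. Apply Fatou's lemma to $(\sup\varphi-\varphi)w_k^2$, and then let $f^2$ concentrate at a point $x$. We find that $\varphi$ is integrable and that
\begin{equation}\label{mean}
\varphi(x)\le R+\frac1{\mu(\M)}\int_\M\varphi\qquad\text{for all }x\in\M .
\end{equation}

Taking $\varphi=-r$ shows that $r$ is integrable. Now let $\varphi_0$ be smooth and bounded with $\|\nabla\varphi_0\|\le1$. We apply \eqref{mean} to $\pm(1-s)\varphi_0-sr$ and let $s\downarrow0$. This shows that the oscillation of $\varphi_0$ is at most $2R$. By smooth truncation, the same holds without assuming that $\varphi_0$ is bounded. In particular $r$ is bounded, so $\M$ is compact. The Carnot-Carath\'eodory distance is given by the dual formula
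\[
d_{cc}(x,y)=\sup\{\varphi_0(x)-\varphi_0(y):\ \varphi_0\in C^\infty(\M),\ \|\nabla\varphi_0\|\le1\}
\]
(see \cite{BG,CKS}). So the diameter is at most $2R$, which is the stated bound.
\end{proof}

\section{A counterexample on the quaternionic contact sphere}

A quaternionic contact manifold of dimension seven has a horizontal bundle of rank four, which is the kernel of an $\mathbb R^3$-valued one-form $\eta$. We follow the conventions of \cite{IPV2}. We denote by $S=\mathrm{Scal}/24$ the normalized scalar curvature of the Biquard connection, and by $T^0$ its trace-free symmetric torsion tensor. Theorem 1.1 of \cite{IPV2} states that, on a compact manifold, the condition
\begin{equation}\label{qcL}
6S\,g+10\,T^0\ge\rho\,g,\qquad\rho>0,
\end{equation}
implies $\lambda_1\ge\rho/3$, provided that the $P$-function of every eigenfunction is nonnegative. This last condition is the Paneitz type hypothesis. The following is the precise form of Theorem \ref{qc}.

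\begin{theorem}
Let $\eta$ be the standard structure on $\mathbb S^7$. There are smooth positive functions $F$, arbitrarily close to $1$ in $C^\infty$, such that $\bar\eta=\eta/F$ satisfies \eqref{qcL} with a constant $\rho>3\lambda_1(\bar\eta)$.
\end{theorem}

\begin{proof}
The standard structure has $S=2$ and $T^0=0$. For $\bar\eta$, the horizontal metric is $\bar g=g/F$ and the volume is multiplied by $F^{-5}$. The conformal change formulas \cite[Section 3]{IMV}, in which $2h=F$, read
\[
\bar S=2F+\frac12LF-\frac{3\|\nabla F\|^2}{2F},\qquad\bar T^0=\frac1F\left(\nabla^2F-\frac{LF}4g\right),
\]
where $\nabla^2F$ is the symmetrized horizontal Hessian. For $F=1+\varepsilon\psi$ they give
\begin{equation}\label{lin}
F\big(6\bar S\bar g+10\bar T^0\big)=12g+\varepsilon\left[\Big(12\psi+\frac12L\psi\Big)g+10\nabla^2\psi\right]+O(\varepsilon^2).
\end{equation}

Write the points of $\mathbb S^7\subset\mathbb H^2$ as $(q_1,q_2)$ and let $s=|q_1|^2\in[0,1]$. The function $2s-1$ is the lift of a first spherical harmonic on the base $\mathbb S^4(1/2)$ of the Hopf fibration. Hence
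\[
\|\nabla s\|^2=4s(1-s),\qquad\nabla^2s=(2-4s)g .
\]
If $\psi=\psi(s)$ is concave, the smallest eigenvalue of the bracket in \eqref{lin} is therefore $6\mathcal D\psi$, where
\[
\mathcal D\psi=2\psi+(4-8s)\psi'+7s(1-s)\psi''.
\]
For $0<\delta<1$ we take the smooth concave function
\[
\psi(s)=\sqrt{1-\delta s}-\frac{s^2}{88}.
\]
We have $\mathcal D(s^2)=22s-28s^2\le22s$, and
\[
\mathcal D\sqrt{1-\delta s}=\frac1{\sqrt{1-\delta s}}\left(2(1-\delta)+2\delta s-\frac{7\delta^2s(1-s)}{4(1-\delta s)}\right)\ge2(1-\delta)+\frac{\delta s}4\ge\frac s4 .
\]
So $\mathcal D\psi\ge0$. For small $\varepsilon>0$, the structure $\bar\eta$ thus satisfies \eqref{qcL} with $\rho=12-O(\varepsilon^2)$.

To bound $\lambda_1(\bar\eta)$ we use the test function $f=\operatorname{Re}q_1$, which has mean zero for the new volume because it is odd. We have $\|\nabla f\|^2=1-s$, and the mean of $f^2$ on a level set of $s$ is $s/4$. The distribution of $s$ under the normalized standard volume is $\dd\nu=6s(1-s)\,\dd s$. Hence
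\[
\lambda_1(\bar\eta)\le4\,\frac{\int_0^1F^{-4}(1-s)\,\dd\nu}{\int_0^1F^{-5}s\,\dd\nu}=4+4\varepsilon\int_0^1(18s-8)\psi\,\dd\nu+O(\varepsilon^2).
\]
Now
\[
\int_0^1(18s-8)\sqrt{1-s}\,\dd\nu=0,\qquad\int_0^1(18s-8)s^2\,\dd\nu=\frac65 .
\]
So $\int_0^1(18s-8)\psi\,\dd\nu$ tends to $-3/220$ as $\delta\to1$. Fix $\delta$ such that this integral is negative. Then $3\lambda_1(\bar\eta)<\rho$ for all sufficiently small $\varepsilon>0$.
\end{proof}

\end{document}
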